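\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\FF}{\mathcal F}
\newcommand{\HH}{\mathsf H}
\newcommand{\NN}{\mathcal N}
\newcommand{\VV}{\mathcal V}
\newcommand{\CC}{\mathbf C}
\renewcommand{\div}{\operatorname{div}}
\renewcommand{\phi}{\varphi}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Universal dynamics of anisotropic minimal hypersurfaces and phase transitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that dilations, acting on the minimizers of an anisotropic surface energy, can reproduce any smooth dynamical system. Given a vector field on a closed manifold of any dimension, we find an open set of smooth, even, uniformly convex integrands on $\R^4$, each admitting a family of minimizers on which dilations act as the flow of an arbitrarily $C^1$-close vector field. Every member of this family is the asymptotic interface of an entire minimizer of the anisotropic Allen--Cahn energy. In high dimension, the same dynamics occur for integrands arbitrarily close to the area. In particular, singularities of minimizers and blow-downs of phase transitions can be chaotic, stably under perturbation of the integrand.
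\end{abstract}

\section{Introduction}
Blow-up analysis is the study of a dynamical system: dilations act on the space of entire minimizers, and the blow-ups at a point form the limit set of an orbit. For the area functional, the monotonicity formula provides a Lyapunov function for this system. Limit sets therefore consist of equilibria, namely cones, and by Simon's theorem \cite{Simon} they reduce to a single cone as soon as one of the cones has a smooth link. For the Allen--Cahn equation, Modica's gradient bound \cite{Modica} leads to a similar monotonicity formula \cite{HT}, and the blow-downs of entire minimizers are again cones (see, e.g., \cite{Farina}).

Allard \cite{Allard} showed that the usual monotonicity formula essentially singles out the area among anisotropic energies. Much of the theory has since been rebuilt without it. Minimizers in $\R^n$ are smooth outside an $\mathcal H^{n-3}$-null set \cite{SSA}, and so are min-max hypersurfaces \cite{DDL}. The Michael--Simon inequality and Allard's regularity theorem were recently extended to this setting \cite{FT,DGPR,DFT}. For phase transitions, monotonicity is known only under a structural condition on the integrand \cite{CFV}. Nevertheless, De Rosa and Pigati \cite{DP} proved a Modica-type bound for general integrands, and used it to show that critical points of bounded index concentrate on stationary integral varifolds.

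Far less is known about the singularities of these objects. They first appear in $\R^4$, where Morgan \cite{Morgan} found an integrand for which the cone over the Clifford torus is minimizing. Mooney and Yang \cite{MY1,MY2} extended this to all Lawson cones and solved the anisotropic Bernstein problem; for related Allen--Cahn solutions see \cite{LWWW}. The singular minimizers in these works are cones. Allard's theorem rules out one kind of formula, and it leaves open whether some other principle constrains the dynamics of dilations.

Our purpose is to show that these dynamics are as complicated as those of arbitrary ordinary differential equations, already for minimizers in $\R^4$.

Let $\mathcal I_n$ be the set of even, $1$-homogeneous functions $F:\R^n\to[0,\infty)$ which are smooth and positive away from the origin, with $D^2F(p)$ positive definite on $p^\perp$ for all $p\ne0$. We give it the topology of $C^\infty(\mathbb S^{n-1})$. A set $E$ is \emph{$F$-minimizing} if it minimizes
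\[
\FF(E;B_R):=\int_{\partial^*E\cap B_R}F(\nu)\,d\mathcal H^{n-1}
\]
under perturbations compactly supported in $B_R$, for all $R$. We denote by $\mathcal M_F$ the space of $F$-minimizing sets whose boundary is singular at the origin and smooth elsewhere, with the $L^1_{loc}$ topology. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $Y$ be a smooth vector field on a closed manifold $N$, and let $\VV$ be a $C^1$-neighborhood of $Y$. There exist $\tau>0$ and a nonempty open set $\mathcal U\subset\mathcal I_4$ with the following property. For every $F\in\mathcal U$ there are a vector field $Y_F\in\VV$, with flow $\Phi_s$, and a continuous injective map $N\ni q\mapsto E_q\in\mathcal M_F$ such that
\begin{equation}\label{eq:conj}
e^sE_q=E_{\Phi_{\tau s}(q)}\quad\text{for all }s\in\R,\ q\in N.
\end{equation}
\end{theorem}

Thus the blow-ups of $E_q$ at the origin are exactly the sets $E_{q'}$ with $q'$ in the $\omega$-limit set of $q$. The dimension of $N$ is arbitrary, while the ambient dimension is the lowest possible by \cite{SSA}. The integrands in Theorem \ref{thm:main} are far from the area, but in high dimension an arbitrarily small anisotropy has the same effect.

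\begin{theorem}\label{thm:area}
Given $N,Y,\VV$, for every sufficiently large even $n$ the conclusion of Theorem \ref{thm:main} holds in $\R^n$, with $\mathcal U\subset\mathcal I_n$ contained in any prescribed neighborhood of the Euclidean norm.
\end{theorem}

We then transfer these dynamics to the energy studied in \cite{DP},
\begin{equation}\label{eq:AC}
\int\left[\e\frac{F(\nabla u)^2}{2}+\frac{W(u)}{\e}\right].
\end{equation}
Here $W$ is any smooth potential with $W(\pm1)=0$, $W''(\pm1)>0$ and $W>0$ elsewhere. We write $\chi_E:=1_E-1_{\R^n\setminus E}$.

\begin{theorem}\label{thm:AC}
The sets in Theorem \ref{thm:main} can be chosen so that the following holds. For all $F\in\mathcal U$ and $q\in N$ there is $u_q:\R^4\to[-1,1]$, minimizing \eqref{eq:AC} with $\e=1$ under compactly supported perturbations, such that
\[
u_q(e^s\,\cdot)-\chi_{E_{\Phi_{-\tau s}(q)}}\to0\quad\text{in }L^1_{loc}(\R^4),\text{ as }s\to\infty.
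\]
\end{theorem}

Structurally stable flows are reproduced exactly, up to orbit equivalence. Here is one instance.

\begin{corollary}\label{cor}
For every $k\ge2$ there is a nonempty open set of integrands $F\in\mathcal I_4$ admitting a set $E\in\mathcal M_F$ and an entire Allen--Cahn minimizer $u$ such that:
\begin{itemize}
\item[(i)] the blow-ups of $E$ at the origin form a closed topological $(2k-1)$-manifold $\mathcal B\subset\mathcal M_F$, which contains no cone;
\item[(ii)] the blow-downs of $u$ are exactly the functions $\chi_{E'}$ with $E'\in\mathcal B$;
\item[(iii)] the action of dilations on $\mathcal B$ is conjugate to an Anosov flow, has positive topological entropy, and has dense periodic orbits;
\item[(iv)] every continuous function on $\mathcal M_F$ which is monotone under dilations is constant on $\mathcal B$.
\end{itemize}
\end{corollary}

\begin{remark}
Since $\mathcal U$ is open, it contains real-analytic integrands, and no genericity assumption on $F$ excludes these examples. The functions $u(\cdot/\e)$ minimize \eqref{eq:AC}, so the regularity theory for limit interfaces proposed in \cite{DP} has to allow for such singularities, even for minimizers. We do not claim that every $Y$ is realized without approximation. Nor do we address the optimal dimension of the singular set, which is raised in \cite{DR}.
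\end{remark}

Let us describe the proof. All our hypersurfaces are small graphs over the cone $\CC=\{|x|=|y|\}\subset\R^d\times\R^d$. Using the logarithm of the radius as time, we reduce the Euler--Lagrange equation to an ODE on the space $K$ of $1$-homogeneous Jacobi fields (Proposition \ref{prop:red}). In $\R^4$, this space is spanned by the Fourier modes lying on a circle whose radius is set by the integrand, so its dimension can be made as large as we wish.

The key step is to compute how the ODE responds to a perturbation of the integrand. Although the problem is variational, the response has a skew-symmetric part, given by \eqref{eq:skew}. With a suitable choice of lattice points, we obtain every vector field which is the sum of a linear map and the gradient of a cubic form (Proposition \ref{prop:models}). This class suffices to approximate all flows (Lemma \ref{lem:ode}). A sub-calibration shows that the resulting hypersurfaces are minimizing (Proposition \ref{prop:min}), and the same construction provides barriers for the Allen--Cahn equation.

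Several ingredients are borrowed. Singular minimal hypersurfaces were built by perturbing cones in \cite{CHS}. The sub-calibration argument is that of De Philippis and Paolini \cite{DePa}, and our barriers are in the spirit of \cite{BDG,MY1}. The reduction is a version of the center manifold method of Kirchg\"assner and Mielke \cite{Kir,Mielke}. Realizing vector fields in a PDE by varying its coefficients is a known strategy for parabolic equations \cite{Pol,Vak}. Universality theorems for potential wells and for the Euler equations appear in \cite{Tao,TdL}, and quadratic systems serve as an intermediate step in \cite{Vak,TdL}. Isotropic Allen--Cahn minimizers asymptotic to cones were constructed in \cite{LWW}.

\section{Preliminaries}

\subsection{Terminology}
We let $n=2d\ge4$ and $m:=n-1$, and use the following notation.
\begin{itemize}
\item $X=(x,y)$ and $p=(p',p'')$: points and covectors in $\R^d\times\R^d$.
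\item $M:=\mathbb S^{d-1}\times\mathbb S^{d-1}$, with points $\theta=(\alpha,\beta)$. A function on $M$ is \emph{even} if it is invariant under $\theta\mapsto-\theta$.
\item $\Delta=\Delta_\alpha+\Delta_\beta$, $\square:=\Delta_\alpha-\Delta_\beta$ and $\tilde\nabla:=(\nabla_\alpha,-\nabla_\beta)$: operators on $M$.
\item $(t,\sigma,\theta)$: the coordinates given by $x=e^{t+\sigma}\alpha$, $y=e^{t-\sigma}\beta$.
\end{itemize}
For a bounded smooth function $v$ on $\R\times M$ we set
\[
\Sigma_v:=\{\sigma=v(t,\theta)\},\qquad E_v:=\{\sigma>v(t,\theta)\}\cup\{y=0,\ x\ne0\}.
\]
Then $e^sE_v=E_{v(\cdot-s)}$. The boundary $\partial E_v=\Sigma_v\cup\{0\}$ is homeomorphic to the cone over $M$, so it is singular precisely at the origin.

\subsection{Anisotropic energy of graphs over the cone}
Let $G$ be even, $1$-homogeneous and smooth away from the origin, not necessarily convex. The volume element is $2e^{2dt}\,dt\,d\sigma\,d\theta$, and on $\Sigma_v$ the Euclidean gradient of $\sigma-v$ equals $\frac12e^{-t}\nu_v$, where
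\[
\nu_v:=\big(e^{-v}[(1-v_t)\alpha-2\nabla_\alpha v],\ -e^{v}[(1+v_t)\beta+2\nabla_\beta v]\big).
\]
Hence the $G$-energy of $\Sigma_v$ is $\int e^{mt}G(\nu_v)\,dt\,d\theta$. We define the operator $\HH_G$ by
\[
\int e^{mt}\,\frac{d}{ds}\Big|_{s=0}G(\nu_{v+s\psi})=\int e^{mt}\,\HH_G(v)\psi\quad\text{for all }\psi\in C_c^\infty(\R\times M).
\]
It is linear in $G$ and commutes with translations in $t$. Its Taylor expansion in $v$ is written
\[
\HH_G(v)=\HH_G(0)+\HH_G'v+Q_G(v)+\dots
\]
We also define even functions $(g,h,b,c)$ on $M$, called the \emph{coefficients} of $G$, by
\[
G(e^{-\mu}\alpha,-e^{\mu}\beta)=g(\theta)+h(\theta)\mu+\tfrac12b(\theta)\mu^2+\tfrac16c(\theta)\mu^3+O(\mu^4).
\]
Using a cut-off in $\mu$, we see that any four smooth even functions are the coefficients of some $G$.

\begin{lemma}\label{lem:exp}
Let $\phi,\psi\in C^\infty(M)$, viewed as functions independent of $t$, and let $B_G(\phi,\psi):=\int_M\psi\,\HH_G'\phi$.
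\begin{itemize}
\item[(a)] $\HH_G(0)=0$ if and only if $h=\square g/(d-1)$.
\item[(b)] If $g=1$ and $h=0$, then $-\HH_G'=(b-1)(\partial_t^2+m\partial_t)+2\Delta+(m-1)b$.
\item[(c)] The form $B_G(\phi,\psi)+(m-1)\int_Mb\phi\psi$ depends only on $g$ and $h$, and
\begin{equation}\label{eq:skew}
B_G(\phi,\psi)-B_G(\psi,\phi)=-2m\int_M\big[g(\psi\Delta\phi-\phi\Delta\psi)+h(\psi\square\phi-\phi\square\psi)\big].
\end{equation}
\item[(d)] If $g=h=b=0$, then $\HH_G'=0$ and $Q_G(\phi)=-\frac{m-1}2c\phi^2$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\nu_v=e^\rho(e^{-\mu}\alpha',-e^\mu\beta')$. Up to cubic terms in $(v,v_t,\nabla v)$,
\[
\rho=|\nabla v|^2-\tfrac12v_t^2,\quad \mu=v+v_t-\tilde\nabla v\cdot\nabla v,\quad
(\alpha',\beta')=\exp_\theta(-2\tilde\nabla v-2v_t\nabla v).
\]
Therefore $G(\nu_v)=g+\ell_1+\ell_2+\dots$, with
\begin{align*}
\ell_1&=h(v+v_t)-2\nabla g\cdot\tilde\nabla v,\\
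\ell_2&=g(|\nabla v|^2-\tfrac12v_t^2)-2v_t\nabla g\cdot\nabla v+2\nabla^2g[\tilde\nabla v,\tilde\nabla v]\\
&\quad-h\tilde\nabla v\cdot\nabla v-2(v+v_t)\nabla h\cdot\tilde\nabla v+\tfrac12b(v+v_t)^2.
\end{align*}
A term $\ell$ contributes $\partial_v\ell-\div_M(\partial_{\nabla v}\ell)-(\partial_t+m)\partial_{v_t}\ell$ to $\HH_G$. For $\ell_1$ this is $2\square g-(m-1)h$, which gives (a). For $\ell_2$ with $g=1$ and $h=0$ we get (b).

In general, $B_G(\phi,\psi)$ is the sum of the Hessian of $\int_M\ell_2|_{v_t=0}$, which is symmetric, and of
\[
m\int_M\psi\,(2\nabla g\cdot\nabla\phi+2\nabla h\cdot\tilde\nabla\phi-b\phi).
\]
An integration by parts gives (c). In case (d) the expansion of $G(\nu_v)$ starts with $\frac16c(v+v_t)^3$.
\end{proof}

\subsection{Anisotropic Allen--Cahn}\label{sec:prelAC}
For $\e=1$, the Euler--Lagrange equation of \eqref{eq:AC} is $\mathcal Au=W'(u)$, where $\mathcal Au:=\div(D(F^2/2)(\nabla u))$. The matrix $A:=D^2(F^2/2)$ is $0$-homogeneous and uniformly positive definite. For smooth $u$ we have $\mathcal Au=A(\nabla u):D^2u$ a.e.; on $\{\nabla u=0\}$ both sides vanish a.e., whatever value is given to $A$.

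Let $U:\R\to(-1,1)$ be the solution of $U'=\sqrt{2W(U)}$, translated so that $\int_\R rU'(r)^2\,dr=0$. It converges exponentially to $\pm1$, and $|U''|\le CU'$. We set
\[
U_1(r):=U'(r)\int_0^r\frac1{U'(s)^2}\int_s^\infty s'\,U'(s')^2\,ds'\,ds.
\]
By the normalization, the inner integral is $O((1+|s|)U'(s)^2)$ at both ends of $\R$. Hence
\begin{equation}\label{eq:U1}
U_1''-W''(U)U_1=-rU',\qquad |U_1|+|U_1'|+|U_1''|\le C(1+r^2)U'.
\end{equation}

\section{A stable criterion for minimality}
In this section we find integrands near which every small stationary graph over $\CC$ is minimizing. A \emph{barrier} of degree $\gamma>1$ for $F\in\mathcal I_n$ is a $\gamma$-homogeneous function $w\in C^\infty(\R^n\setminus\{0\})$, without critical points and with the same sign as $|x|-|y|$, such that
\begin{equation}\label{eq:bar}
w\,\div(DF(\nabla w))\ge c_0\,w^2|X|^{-\gamma-1}\quad\text{for some }c_0>0.
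\end{equation}
Fix $\chi\in C_c^\infty((-1,1);[0,1])$ equal to $1$ on $[-\frac12,\frac12]$. For small $v$, the map $\Psi_v(t,\sigma,\theta):=(t,\sigma+\chi(\sigma)v(t,\theta),\theta)$ extends to a diffeomorphism of $\R^n\setminus\{0\}$ which sends $\CC\setminus\{0\}$ to $\Sigma_v$.

\begin{proposition}\label{prop:min}
Let $w$ be a barrier for $F_0$. There is $\e_0>0$ such that the following holds. If $F\in\mathcal I_n$ and a smooth $v$ satisfy
\[
\|F-F_0\|_{C^3(\mathbb S^{n-1})}+\|v\|_{C^3(\R\times M)}<\e_0,\qquad\HH_F(v)=0,
\]
then \eqref{eq:bar} holds for $F$ and $w_v:=w\circ\Psi_v^{-1}$, and $E_v\in\mathcal M_F$.
\end{proposition}

\begin{proof}
The assumptions are invariant under dilations, so it suffices to check \eqref{eq:bar} on a fixed annulus. There, the function $J:=\div(DF(\nabla w_v))\circ\Psi_v$ is $C^1$-close to $J_0:=\div(DF_0(\nabla w))$. Both vanish on $\CC$: for $J_0$ this follows from \eqref{eq:bar}, while $J|_\CC$ is the $F$-mean curvature of $\Sigma_v$. Since $\nabla w\neq0$, the quotient $J/w$ is uniformly close to $J_0/w$. This proves the first claim.

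The vector field $\xi:=DF(\nabla w_v)$ is bounded, and $|\div\xi|\le C/|X|$, so the origin does not contribute to its distributional divergence. We have $\xi\cdot p\le F(p)$ for all $p$, with equality along $\Sigma_v$ when $p$ is the inner normal of $E_v=\{w_v>0\}$. If $E'\triangle E_v\Subset B_R$, the divergence theorem gives
\[
\FF(E';B_R)-\FF(E_v;B_R)\ge\int(1_{E_v}-1_{E'})\div\xi\ge0,
\]
because $\div\xi$ has the sign of $w_v$.
\end{proof}

For an even integer $s\ge2$, consider the power mean
\[
P_s(p):=\Big(\frac{|p'|^s+|p''|^s}2\Big)^{1/s}.
\]
It is convex and smooth away from the origin, and its coefficients are $(1,0,s,0)$. Note that $P_2=|\cdot|/\sqrt2$.

\begin{lemma}\label{lem:bar}
(a) If $d\ge4$, then $P_2$ has a barrier.

(b) If $d=2$ and $s$ is large, then
\[
F^{(s)}:=\frac{s-4}{s-2}P_s+\frac2{s-2}P_2\in\mathcal I_4
\]
has a barrier of degree $3/2$. Its coefficients are $(1,0,s-2,0)$.
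\end{lemma}

\begin{proof}
Let $w=|x|^\gamma-|y|^\gamma$ and $\kappa:=(\gamma-1)s$. Then
\[
DP_s(\nabla w)=2^{-1/s}\,\frac{(|x|^{\kappa-\gamma}x,\,-|y|^{\kappa-\gamma}y)}{(|x|^\kappa+|y|^\kappa)^{1-1/s}},
\]
and taking the divergence we find
\begin{equation}\label{eq:div}
\div(DP_s(\nabla w))=\frac{(d-1)\sinh((2\kappa-\gamma)\sigma)-(\kappa-\gamma+d)\sinh(\gamma\sigma)}{2e^t\cosh(\kappa\sigma)^{2-1/s}}.
\end{equation}
By symmetry we only consider $\sigma>0$, where $\sinh(\lambda\sigma)/\lambda$ is increasing in $\lambda>0$.

(a) Take $s=2$ and $\gamma=7/2$, so that $\kappa=5$. The numerator is at least
\[
\Big(d-1-\frac7{13}\Big(d+\frac32\Big)\Big)\sinh\frac{13\sigma}2=\frac{12d-47}{26}\sinh\frac{13\sigma}2.
\]
For $d\ge4$, the divergence is then at least $c\min\{\sigma,1\}/|x|$, which gives \eqref{eq:bar}. The function $w$ is of class $C^3$, and smoothing it near $\{x=0\}\cup\{y=0\}$ preserves the inequality.

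(b) Take $\gamma=3/2$, so that $\kappa=s/2$. For $s\ge20$ the numerator is at least
\[
\Big(1-\frac{3(s+1)}{4s-6}\Big)\sinh\big((s-\tfrac32)\sigma\big)\ge\frac18\sinh\big((s-\tfrac32)\sigma\big).
\]
Since $\cosh^2(s\sigma/2)\le e^{s\sigma}$, the divergence is at least $ce^{-t}\sigma$ for $0\le\sigma\le1$, with $c$ independent of $s$.

On $\{\sigma\ge1\}$ we have $|\nabla_yw|\le e^{-1}|\nabla_xw|$. We smooth $w$ near $\{y=0\}$, and symmetrically near $\{x=0\}$, by a $C^1$-small modification independent of $s$. We can keep it homogeneous and a function of $|x|,|y|$, with $|\nabla_yw|\le\frac12|\nabla_xw|$ on $\{\sigma\ge1\}$. On the closure of this region in the unit sphere, as $s\to\infty$,
\[
\div(DP_s(\nabla w))\to\div\frac{x}{|x|}=\frac1{|x|}\quad\text{uniformly}.
\]
So \eqref{eq:bar} holds for $P_s$, with a constant independent of large $s$. Finally, $\div(DP_2(\nabla w))$ is smooth and vanishes on $\CC$, so it is bounded by $C|w||X|^{-5/2}$. Its weight $2/(s-2)$ tends to zero, and the claim follows.
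\end{proof}

\section{Reduction to an ordinary differential equation}
In this section we fix $F_0\in\mathcal I_n$ whose coefficients satisfy $g=1$, $h=0$ and $b=b_0>1$, and we describe a finite-dimensional family of small solutions to perturbations of its Jacobi equation. We set $a:=b_0-1$ and
\begin{gather*}
L:=-\HH_{F_0}'=a(\partial_t^2+m\partial_t)+2\Delta+(m-1)b_0,\\
K:=\{\phi\in C^\infty(M):\Delta\phi+(d-1)b_0\phi=0\}.
\end{gather*}
We give $K$ the inner product $\int_Ma\phi\psi$. For a function $\psi$ on $M$, we define $\Pi\psi\in K$ by $\int_Ma(\Pi\psi)\phi=\int_M\psi\phi$ for all $\phi\in K$. The $2$-jet of a function $v$ on $\R\times M$ is denoted by $j^2v$.

\begin{proposition}\label{prop:red}
Given a ball $B_R\subset K$, there are $R',C,\vartheta_0>0$ such that the following holds. Let $\NN(v)=\NN(\theta,j^2v)$, where $\NN$ is a smooth function whose $C^5$ norm on $\{|j^2v|\le R'\}$ is at most $\vartheta\le\vartheta_0$. Then there is a bounded $C^1$ vector field $f$ on $K$, with orbits $t\mapsto\zeta_z(t)$, $\zeta_z(0)=z$, such that
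\begin{equation}\label{eq:red}
\big\|f(z)-m^{-1}\Pi\NN(z)\big\|_{C^1(B_R)}\le C\vartheta^2.
\end{equation}
Moreover, whenever the whole orbit $\zeta_z$ lies in $B_R$, the equation $Lv=\NN(v)$ has a solution $v_z$ with
\[
\|v_z\|_{C^{3,1/2}(\R\times M)}\le C,\qquad \Pi(av_z(t,\cdot))=\zeta_z(t),\qquad v_z(\cdot+s)=v_{\zeta_z(s)},
\]
and $z\mapsto v_z$ is continuous for locally uniform convergence.
\end{proposition}

\begin{proof}
For $\eta\ge0$ we use the spaces $C^k_\eta$ with norm
\[
\sup_te^{-\eta|t|}\|\cdot\|_{C^{k,1/2}([t-1,t+1]\times M)}.
\]
Decompose $v=\zeta+v^\perp$, with $\zeta(t)\in K$ and $\Pi(av^\perp)=0$. The equation $Lv=\psi$ becomes
\[
\zeta''+m\zeta'=\Pi\psi,\qquad Lv^\perp=\psi-a\Pi\psi.
\]
The first equation is solved by $\zeta'(t)=\int_{-\infty}^te^{-m(t-s)}\Pi\psi(s)\,ds$. The indicial roots of the second satisfy $\lambda^2+m\lambda+\mu=0$, where $\mu$ is a nonzero eigenvalue of the self-adjoint operator $a^{-1}(2\Delta+(m-1)b_0)$. As $\mu$ is real, these roots avoid a strip around the imaginary axis.

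By the linear theory on cylinders \cite{MP}, there is therefore $\eta>0$ for which we have a solution operator
\[
T:\psi\mapsto\xi:=(\zeta',v^\perp),
\]
commuting with translations and bounded from $C^1_{\eta'}$ to $\mathcal Y_{\eta'}:=C^2_{\eta'}\times C^3_{\eta'}$, for all $\eta'\in[0,2\eta]$.

Fix $\kappa\in C_c^\infty(K;K)$ equal to the identity on $B_R$. Given $z\in K$ and $\xi=(\zeta',v^\perp)$, set $\zeta(t):=z+\int_0^t\zeta'$. The jet of $\zeta+v^\perp$ is a linear function of $\zeta,\zeta',\zeta''$ and $j^2v^\perp$. Let $\tilde\NN(z,\xi)$ be obtained from $\NN(\zeta+v^\perp)$ by replacing the undifferentiated $\zeta$ with $\kappa(\zeta)$.

Let $\mathcal S$ be the closed unit ball of $\mathcal Y_0$. It is complete for the norm of $\mathcal Y_\eta$. On $K\times\mathcal S$ the arguments of $\NN$ are bounded in $C^1_0$, and this determines $R'$. By the product and chain rules in H\"older spaces, on $K\times\mathcal S$ we have $\|\tilde\NN\|_{C^1_0}\le C\vartheta$ and, writing $\mathsf d:=|\bar z-z|+\|\bar\xi-\xi\|_{\mathcal Y_\eta}$,
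\begin{align}
\|\tilde\NN(\bar z,\bar\xi)-\tilde\NN(z,\xi)\|_{C^1_\eta}&\le C\vartheta\,\mathsf d,\label{eq:lip}\\
\|\tilde\NN(\bar z,\bar\xi)-\tilde\NN(z,\xi)-D\tilde\NN(z,\xi)[\bar z-z,\bar\xi-\xi]\|_{C^1_{2\eta}}&\le C\vartheta\,\mathsf d^2.\label{eq:taylor}
\end{align}
Here the formal linearization $D\tilde\NN$ has norm at most $C\vartheta$, for both weights $\eta$ and $2\eta$.

For small $\vartheta_0$, the map $\xi\mapsto T\tilde\NN(z,\xi)$ is a contraction of $\mathcal S$. Its fixed point $\xi_z=(\zeta_z',v_z^\perp)$ satisfies
\[
\|\xi_z\|_{\mathcal Y_0}\le C\vartheta,\qquad\|\xi_{\bar z}-\xi_z\|_{\mathcal Y_\eta}\le C\vartheta|\bar z-z|.
\]
By uniqueness, $\xi_z(\cdot+s)=\xi_{\zeta_z(s)}$. Hence $\zeta_z$ is an orbit of $f(z):=\zeta_z'(0)$. If it stays in $B_R$, the cut-off is inactive, and $v_z:=\zeta_z+v_z^\perp$ has the stated properties.

For $e\in K$, let $\dot\xi_z[e]\in\mathcal Y_\eta$ be the solution of $\dot\xi=T\,D\tilde\NN(z,\xi_z)[e,\dot\xi]$. Its norm is at most $C\vartheta|e|$. By \eqref{eq:taylor},
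\[
\|\xi_{\bar z}-\xi_z-\dot\xi_z[\bar z-z]\|_{\mathcal Y_{2\eta}}\le C|\bar z-z|^2,
\]
so $f$ is of class $C^{1,1}$. Since $\xi_z$ and $\dot\xi_z$ are $O(\vartheta)$, we also have, in $\mathcal Y_{2\eta}$,
\[
\xi_z=T\tilde\NN(z,0)+O(\vartheta^2),\qquad\dot\xi_z[e]=T\,D\tilde\NN(z,0)[e,0]+O(\vartheta^2|e|).
\]
For $z\in B_R$, the function $\tilde\NN(z,0)=\NN(z)$ is independent of $t$, so the first component of $T\tilde\NN(z,0)$ is $m^{-1}\Pi\NN(z)$. This gives \eqref{eq:red}.
\end{proof}

\section{Realization of arbitrary flows}
We now fix $N$, $Y$ and an open neighborhood $\VV$, and prove Theorems \ref{thm:main} and \ref{thm:area}.

A compact invariant $C^1$ manifold $N'$ of a vector field $Z$ is \emph{normally attracting} if the linearized flow contracts the normal directions exponentially, and exponentially faster than the tangent ones. We say that $Z$ \emph{carries} $\VV$ if it has such a manifold $N'$, together with a smooth map $\pi$ from a neighborhood of $N'$ to $N$, such that $\pi|_{N'}$ is a $C^1$ diffeomorphism and $\pi_*(Z|_{N'})\in\VV$. We use two classical theorems.
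\begin{itemize}
\item[(F1)] Normally attracting manifolds persist, and move continuously in $C^1$, under $C^1$-small perturbations of the field \cite{Fen1,HPS}. Hence, if $Z$ carries $\VV$, so does any field sufficiently $C^1$-close to $Z$ near $N'$.
\item[(F2)] Consider a smooth system
\[
z_1'=Z_1(z_1,z_2),\qquad z_2'=\Lambda Z_0(z_1,z_2)+Z_2(z_1,z_2).
\]
Assume that $Z_0$ vanishes on a smooth graph $z_2=H(z_1)$, and that on this graph all eigenvalues of $D_{z_2}Z_0$ have negative real part. Then, over any compact set and for large $\Lambda$, there is a locally invariant graph which attracts at a rate comparable to $\Lambda$ and tends to $H$ in $C^2$ as $\Lambda\to\infty$ \cite{Fen2}. Hence, if $Z_1(z_1,H(z_1))$ carries $\VV$, so does the full system for large $\Lambda$.
\end{itemize}

\begin{lemma}\label{lem:ode}
For every large $D$ there are a linear map $S$ and a cubic form $V$ on $\R^D$ such that $z\mapsto Sz+\nabla V(z)$ carries $\VV$.
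\end{lemma}

\begin{proof}
Embed $N$ in $\R^j\setminus\{0\}$ and let $\pi$ be the nearest-point projection. For large $\lambda$, the field $Y(\pi(\xi))-\lambda(\xi-\pi(\xi))$ carries $\VV$. Cut it off away from $N$ and approximate it in $C^1$ on a large ball. By (F1), we get a polynomial field without constant term, $\sum_{1\le|I|\le r}a_I\xi^I$, which carries $\VV$.

Introduce a variable $\xi_I$ for each multi-index with $1\le|I|\le r$, those with $|I|=1$ being the coordinates of $\xi$. For $|I|\ge2$ choose a splitting $I=I'+I''$ into nonzero multi-indices, and consider
\begin{equation}\label{eq:quad}
\xi'=\sum_Ia_I\xi_I,\qquad\xi_I'=\Lambda(\xi_{I'}\xi_{I''}-\xi_I)\quad\text{for }|I|\ge2.
\end{equation}
The fast part vanishes on the graph $\xi_I=\xi^I$, and its differential in the fast variables is triangular with diagonal $-1$. By (F2), we can fix $\Lambda$ so that \eqref{eq:quad} carries $\VV$.

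Now let $z_I:=\epsilon^{|I|}\xi_I$, for a small $\epsilon>0$. In these variables \eqref{eq:quad} is the sum of a linear field $Sz$ and of the terms $\Lambda z_{I'}z_{I''}$ in the components $I$. Set
\[
V(z):=\Lambda\sum_{|I|\ge2}z_Iz_{I'}z_{I''}.
\]
Then $Sz+\nabla V$ differs from \eqref{eq:quad} by the terms $\Lambda z_Iz_{I''}$ in the components $I'$, and by the symmetric ones. In the original variables such a term reads $\Lambda\epsilon^{2|I''|}\xi_I\xi_{I''}$, which tends to zero in $C^1_{loc}$ as $\epsilon\to0$. We conclude by (F1). To increase $D$, we add strongly attracting linear directions.
\end{proof}

The next result produces all such fields from perturbations of the integrand. Recall that $K$ and $\Pi$ depend on $F_0$.

\begin{proposition}\label{prop:models}
Assume either $d=2$ and $D\ge1$, or $d=D\ge4$. There is $F_0\in\mathcal I_{2d}$ with $g=1$, $h=0$, $b_0>1$ and with a barrier, together with an orthogonal splitting $K=K_1\oplus K_2$, $\dim K_1=D$, such that:
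\begin{itemize}
\item[(i)] $\Pi Q_{F_0}(z)=0$ for all $z\in K$;
\item[(ii)] every cubic form on $K_1$ equals $z\mapsto\int_Mcz^3$ for some smooth even $c$;
\item[(iii)] every bilinear form on $K_1$ is the restriction of $B_G$, for some $G$ with $\HH_G(0)=0$;
\item[(iv)] for some smooth even $b_*$, the form $\int_Mb_*\phi\psi$ vanishes on $K_1\times K$ and is positive definite on $K_2$.
\end{itemize}
If $d=2$, the barrier has degree $3/2$. If $d\ge4$, then $F_0$ can be taken arbitrarily $C^\infty$-close to $P_2$.
\end{proposition}

\begin{proof}
We first observe that (ii) and (iii) hold if $K_1$ has a basis of even functions $\psi_1,\dots,\psi_D$ such that:
\begin{itemize}
\item[(A)] the products $\psi_i\psi_j\psi_l$, $i\le j\le l$, are linearly independent;
\item[(B)] $\psi_j\square\psi_i-\psi_i\square\psi_j=(\lambda_i-\lambda_j)\psi_i\psi_j$ for distinct constants $\lambda_i$;
\item[(C)] the functions $\square(\psi_i\psi_j)$, $i<j$, are linearly independent.
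\end{itemize}
Indeed, (A) gives (ii) by duality. For (iii), take $h=\square g/(d-1)$. The first term in \eqref{eq:skew} vanishes on $K\times K$, so by (B)
\[
B_G(\psi_i,\psi_j)-B_G(\psi_j,\psi_i)=-\frac{2m(\lambda_i-\lambda_j)}{d-1}\int_Mg\,\square(\psi_i\psi_j).
\]
By (C), we can prescribe the skew part by choosing $g$. By (A), the products $\psi_i\psi_j$ with $i\le j$ are independent. Hence, by Lemma \ref{lem:exp}(c), we can then prescribe the symmetric part by choosing $b$.

\smallskip
\emph{The case $d=2$.} We use angular coordinates on $M=\R^2/2\pi\Z^2$ and identify $\Z^2$ with the Gaussian integers. The number $\omega:=(15+8\sqrt{-1})/17$ has modulus one, and its minimal polynomial over $\Z$ is $17T^2-30T+17$. By Gauss's lemma, any integer polynomial vanishing at $\omega$ has leading coefficient divisible by $17$. In particular $\omega$ is not a root of unity.

Let $R_0$ be a large even multiple of $17^D$, and let $k_j:=R_0\omega^j\in(2\Z)^2$ for $j=1,\dots,D$. Then
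\begin{equation}\label{eq:indep}
\textstyle\sum_jn_jk_j\ne0\quad\text{for all integers }|n_j|\le16,\text{ not all zero}.
\end{equation}
We take $F_0:=F^{(s)}$ from Lemma \ref{lem:bar}, with $s=R_0^2+2$. Then $b_0=R_0^2$, so $K$ is spanned by the functions $\cos(k\cdot\theta)$ and $\sin(k\cdot\theta)$ with $k\in\Z^2$, $|k|=R_0$. Let $K_1$ be spanned by $\psi_j:=\cos(k_j\cdot\theta)$, and $K_2$ by the remaining sines and cosines. The $\psi_j$ are even, since the antipodal map is the translation by $(\pi,\pi)$.

The operator $Q_{F_0}$ has constant coefficients. Thus the frequencies of $Q_{F_0}(z)$ have the form $k+l$ with $|k|=|l|=R_0$. Since $\Z^2$ contains no equilateral triangle, $|k+l|\ne R_0$, and (i) follows.

By \eqref{eq:indep}, the frequency $k_i+k_j+k_l$ occurs in $\psi_i\psi_j\psi_l$ and in no other triple product, which gives (A). Next, $\square$ multiplies the mode of frequency $k$ by $-\operatorname{Re}(k^2)$. So (B) holds with $\lambda_j=-R_0^2\operatorname{Re}\omega^{2j}$; these numbers are distinct because $\omega$ is not a root of unity. For the same reason,
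\[
\operatorname{Re}\big((k_i+k_j)^2\big)=R_0^2\,|1+\omega^{i-j}|^2\operatorname{Re}\omega^{i+j}\neq0.
\]
Therefore the frequency $k_i+k_j$ occurs in $\square(\psi_i\psi_j)$, and by \eqref{eq:indep} in no other function of this family. This is (C).

For (iv), take $b_*:=1-2\sum_j\cos(2k_j\cdot\theta)$. If $|k|=|l|=R_0$ and $k+l=\pm2k_j$, then $k=l=\pm k_j$. Hence the form is diagonal in the trigonometric basis. The average of $b_*\phi^2$ is $0$ for $\phi=\psi_j$, is $1$ for $\phi=\sin(k_j\cdot\theta)$, and is $1/2$ for the other basis elements.

\smallskip
\emph{The case $d=D\ge4$.} For small $e\in\R^d$, consider the operator $-\Delta+\sum_ie_i\alpha_i^2$ on $\mathbb S^{d-1}$. It commutes with the coordinate reflections. So its $d$ eigenvalues $\mu_j(e)$ near $d-1$ are smooth in $e$, with smoothly varying eigenfunctions close to $\alpha_j$, odd in $\alpha_j$ and even in the other variables. The matrix
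\[
\frac{\partial\mu_j}{\partial e_i}(0)=\frac{\int\alpha_i^2\alpha_j^2}{\int\alpha_j^2}=\frac{1+2\delta_{ij}}{d+2}
\]
is invertible. Hence, for small $\epsilon>0$, there are potentials $\Omega^\pm$ of this form with eigenvalues $d-1\pm\epsilon j$. Let $\phi_j^\pm$ be the corresponding eigenfunctions.

Define $b_0:=2-(\Omega^+(\alpha)+\Omega^-(\beta))/(d-1)$, and define $F_0$ by
\[
(F_0-P_2)(e^{-\mu}\alpha,-e^\mu\beta)=\tfrac12\chi(\mu)(b_0-2)\mu^2.
\]
Then $F_0\to P_2$ smoothly as $\epsilon\to0$. It has a barrier, by Lemma \ref{lem:bar} and by Proposition \ref{prop:min} with $v=0$. Two eigenvalues of $-\Delta$ on $\mathbb S^{d-1}$ add up to $2(d-1)$ only if both equal $d-1$. Separating variables, we see that for small $\epsilon$ the space $K$ is spanned by the even functions
\[
\psi_j:=\phi_j^+(\alpha)\phi_j^-(\beta),\qquad j=1,\dots,d.
\]
We take $K_1:=K$ and $b_*:=0$.

The operator $Q_{F_0}$ commutes with $\alpha\mapsto-\alpha$. The elements of $K$ change sign under this map, so their images under $Q_{F_0}$ are invariant, and (i) follows. Since $\psi_j\to\alpha_j\beta_j$ as $\epsilon\to0$, (A) holds. The identity $\square\psi_j=(\Omega^+(\alpha)-\Omega^-(\beta)-2\epsilon j)\psi_j$ gives (B).

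The functions in (C) have different parities under the reflections of $\alpha$, so it is enough to show that none of them vanishes. If $\square(\psi_i\psi_j)=0$, then $\phi_i^+\phi_j^+$ is an eigenfunction of the Laplacian. Write $\Omega^+=\epsilon\dot\Omega+O(\epsilon^2)$. The quadratic form $\dot\Omega$ is not a multiple of $|\alpha|^2$, because it splits the eigenvalues. The function $(\dot\Omega-j)\alpha_j$ is a spherical harmonic of degree three, and first-order perturbation theory gives, with a suitable normalization,
\begin{align*}
\phi_j^+&=\alpha_j-\frac{\epsilon(\dot\Omega-j)\alpha_j}{2d+4}+O(\epsilon^2),\\
\phi_i^+\phi_j^+&=\Big(1+\frac{\epsilon(i+j)}{2d+4}\Big)\alpha_i\alpha_j-\frac{\epsilon\,\dot\Omega\,\alpha_i\alpha_j}{d+2}+O(\epsilon^2).
\end{align*}
As $|\alpha|^2$ does not divide $\dot\Omega\alpha_i\alpha_j$, for small $\epsilon>0$ the last function has nonzero harmonic components of degrees two and four. So it is not an eigenfunction, and (C) holds.
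\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:area}]
Take $D\ge4$, $S$ and $V$ from Lemma \ref{lem:ode}. Apply Proposition \ref{prop:models}, with $d=2$ for Theorem \ref{thm:main} and with $d=D$ for Theorem \ref{thm:area}. We identify $K_1$ isometrically with $\R^D$.

Let $G_2$ satisfy $\HH_{G_2}(0)=0$, let $G_3$ have coefficients $(0,0,0,c)$, and consider the vector field on $K$
\[
Z(z):=-\Pi\big(\HH_{G_2}'z+Q_{G_3}(z)\big).
\]
Its linear part represents the form $-B_{G_2}$. By Lemma \ref{lem:exp}(d), its quadratic part is the gradient of $\frac{m-1}6\int_Mcz^3$. By (ii) and (iii), we can choose $G_2$ and $G_3$ so that, for $z\in K_1$, the $K_1$-component of $Z(z)$ is $Sz+\nabla V(z)$.

We then add $\Lambda b_*$ to the coefficient $b$ of $G_2$. By (iv) and Lemma \ref{lem:exp}(c), this only adds to $Z$ the term $-\Lambda S_*z_2$, where $z_2$ is the $K_2$-component of $z$ and $S_*$ is positive definite on $K_2$. By (F2), we can fix $\Lambda$ so that $Z$ carries $\VV$. Let $B_R$ be an open ball containing the invariant manifold.

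Fix a small $\eta>0$. For $\delta>0$, let $\mathcal U$ be the set of integrands of the form
\[
F=F_0+\eta G_3+\eta\delta G_2+G,\qquad\|G\|_{C^8(\mathbb S^{n-1})}<\delta^3.
\]
For small $\eta$ and $\delta$, this is a nonempty open set, and its elements are within $\e_0/2$ of $F_0$ in $C^3$, where $\e_0$ is given by Proposition \ref{prop:min}. For $F\in\mathcal U$, Lemma \ref{lem:exp} gives $\delta^{-1}\HH_F(\delta v)=-Lv+\NN(v)$, where
\[
\NN(v)=\delta Q_{F_0}(v)+\eta\delta\big(\HH_{G_2}'v+Q_{G_3}(v)\big)+O(\delta^2).
\]
The error is measured in $C^5$ on bounded sets of jets, and is uniform in $F\in\mathcal U$. We apply Proposition \ref{prop:red} with $\vartheta=O(\delta)$. By (i), the term $\delta Q_{F_0}$ drops out of \eqref{eq:red}. Setting $\tau:=\eta\delta/m$, we get
\[
\|-f/\tau-Z\|_{C^1(B_R)}\le C\delta/\eta.
\]

We now fix $\delta$ small. By (F1), for all $F\in\mathcal U$ the field $-f/\tau$ carries $\VV$, on a manifold $N'\subset B_R$. We set
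\[
Y_F:=\pi_*\big((-f/\tau)|_{N'}\big),\qquad E_{\pi(z)}:=E_{\delta v_z}\quad\text{for }z\in N'.
\]
The function $\delta v_z$ solves the elliptic equation $\HH_F=0$ and is $O(\delta)$ in $C^{3,1/2}$. By Schauder estimates it is smooth, with all derivatives bounded. Proposition \ref{prop:min} shows that $E_q\in\mathcal M_F$.

The map $q\mapsto E_q$ is continuous. It is injective because $z=\Pi(av_z(0,\cdot))$. The identities $e^sE_v=E_{v(\cdot-s)}$ and $v_z(\cdot-s)=v_{\zeta_z(-s)}$ give \eqref{eq:conj}.

In the case $d=D$, the integrand $F_0+\eta G_3+\eta\delta G_2$ can be made arbitrarily $C^\infty$-close to $P_2$. Multiplying $\mathcal U$ by $\sqrt2$ and intersecting with the prescribed neighborhood, we obtain Theorem \ref{thm:area}.
\end{proof}

\section{Entire minimizers of the Allen--Cahn energy}
In this section we prove Theorem \ref{thm:AC} and Corollary \ref{cor}. We fix $F\in\mathcal U\subset\mathcal I_4$ and $E=E_q$, and we write $w$ for the function $w_v$ given by Proposition \ref{prop:min}. Thus $E=\{w>0\}$ and
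\begin{equation}\label{eq:w}
\begin{gathered}
|D^kw|\le C_k|X|^{3/2-k},\qquad|\nabla w|\ge c|X|^{1/2},\\
w\,\div(DF(\nabla w))\ge cw^2|X|^{-5/2}.
\end{gathered}
\end{equation}
Let $r_\ell$ be the signed distance from $\{w=\ell\}$, measured in the norm dual to $F$ and positive on $\{w>\ell\}$. For $\ell>0$ we also let $\varrho:=(|X|^2+\ell^{4/3})^{1/2}$.

The level set $\{w=\ell\}$ has mean curvature at least $c\ell\varrho^{-5/2}$. This is not enough to absorb the error, of order $\varrho^{-2}$, made by the profile $U(r_\ell)$. It does suffice once the profile is corrected by $U_1$.

\begin{lemma}\label{lem:sub}
For some $\ell_0>0$ there is a continuous family $(u_\ell^-)_{\ell\ge\ell_0}$ of smooth functions on $\R^4$ such that:
\begin{itemize}
\item[(a)] $\mathcal Au_\ell^--W'(u_\ell^-)\ge\varrho^{-3}$ a.e.;
\item[(b)] $u_\ell^-<U(r_0)$ on $\R^4$;
\item[(c)] $u_\ell^-<-1$ on any given ball, once $\ell$ is large;
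\item[(d)] $u_{\ell_0}^-(X)\to1$ as $|X|\to\infty$ in $\{w\ge\epsilon|X|^{3/2}\}$, for every $\epsilon>0$.
\end{itemize}
\end{lemma}

\begin{proof}
We write $r:=r_\ell$. All constants will be independent of $\ell$. On $\{w=\ell\}$ the function $\varrho$ is comparable to $|X|$, and by \eqref{eq:w} this hypersurface is uniformly smooth at scale $\varrho$. Hence, for a small $c_1>0$, on $\{|r|<c_1\varrho\}$ the function $r$ is smooth, with
\[
F(\nabla r)=1,\qquad|D^kr|\le C_k\varrho^{1-k}.
\]
Expanding $\mathcal Ar=\div(DF(\nabla r))$ along the segments which realize the distance, we get
\[
\mathcal Ar=H_0+H_1r+O(r^2\varrho^{-3}).
\]
Here $H_0$ and $H_1$ are constant along these segments, $|D^kH_1|\le C_k\varrho^{-2-k}$, and $H_0\ge c\ell\varrho^{-5/2}$ by \eqref{eq:w}.

For a constant $\Lambda\ge1$ to be chosen, we set
\[
u_\ell^-:=\tilde\chi\,\big(U(r)+H_1U_1(r)\big)+(1-\tilde\chi)\operatorname{sgn}(r)-\Lambda\varrho^{-3},\qquad\tilde\chi:=\chi\Big(\frac r{c_1\varrho}\Big).
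\]
We will take $\ell_0$ large in terms of $\Lambda$, so that in particular $\varrho\ge\Lambda$.

On $\{|r|\ge c_1\varrho/2\}$ we have $u_\ell^-=\pm1-\Lambda\varrho^{-3}+O(e^{-c\varrho})$ in $C^2$. So the left-hand side of (a) equals $(W''(\pm1)+o(1))\Lambda\varrho^{-3}$, as $\ell_0\to\infty$.

On $\{|r|<c_1\varrho/2\}$, we have
\begin{align*}
\nabla u_\ell^-&=(U'+H_1U_1')\nabla r+O(\varrho^{-3}),\\
D^2u_\ell^-&=(U''+H_1U_1'')\nabla r\otimes\nabla r+(U'+H_1U_1')D^2r+O(\varrho^{-3}),
\end{align*}
with implied constants independent of $\Lambda$. By \eqref{eq:U1}, after decreasing $c_1$ we have $U'+H_1U_1'\ge U'/2$ and $|D^2u_\ell^-|\le C(U'+\varrho^{-3})$. The matrix $A$ is discontinuous at the origin, but its homogeneity gives
\[
|A(\nabla u_\ell^-)-A(\nabla r)|\le C\min\{1,\varrho^{-3}/U'\}.
\]
Therefore $\mathcal Au_\ell^-=A(\nabla r):D^2u_\ell^-+O(\varrho^{-3})$ a.e. Using $A(\nabla r)[\nabla r,\nabla r]=1$ and $U''=W'(U)$, we arrive at
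\begin{align*}
\mathcal Au_\ell^--W'(u_\ell^-)&=H_0U'+H_1\big(rU'+U_1''-W''(U)U_1\big)+\Lambda W''(U)\varrho^{-3}+O(\varrho^{-3})\\
&\ge c\ell\varrho^{-5/2}U'+\big(\Lambda W''(U)-C\big)\varrho^{-3},
\end{align*}
where the coefficient of $H_1$ vanishes by \eqref{eq:U1}. Outside a bounded interval of values of $r$ we have $W''(U)\ge c>0$. So we can fix $\Lambda$ such that (a) holds there, as well as on $\{|r|\ge c_1\varrho/2\}$. On the bounded interval we have $U'\ge c$, and (a) holds once $\ell_0$ is large.

We turn to (b), noting that $r\le r_0$. Where $|r|\ge\varrho^{1/4}$ we have
\begin{equation}\label{eq:tail}
u_\ell^-=U(r)-\Lambda\varrho^{-3}+O(e^{-c\varrho^{1/4}})<U(r)\le U(r_0).
\end{equation}
Where $|r|\le\varrho^{1/4}$, \eqref{eq:U1} gives $|H_1U_1|\le C\varrho^{-3/2}U'$, and so $u_\ell^-<U(r+C\varrho^{-3/2})$. Near such a point $|\nabla w|\le C\varrho^{1/2}$, so any path joining $\{w=0\}$ to $\{w=\ell\}$ there has length at least $c\varrho^{-1/2}$. Hence $r_0\ge r+c\varrho^{-1/2}$, and (b) follows for large $\ell_0$.

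On a given ball we have $r\le-c\varrho$ for large $\ell$. In the region considered in (d) we have $r\ge c(\epsilon)\varrho$ for large $|X|$. Thus (c) and (d) follow from the expansion in \eqref{eq:tail}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:AC}]
Let $u^R$ minimize \eqref{eq:AC} in $B_R$, with $\e=1$ and boundary values $U(r_0)$. By truncation we have $|u^R|\le1$. By \cite[Chapter 4]{LU}, it is continuous on $\overline{B_R}$ and obeys interior $C^{1,\alpha}$ bounds independent of $R$.

We claim that $u_{\ell_0}^-<u^R$. By Lemma \ref{lem:sub}(c), $u_\ell^-<u^R$ on $\overline{B_R}$ for large $\ell$. If the claim fails, then for some $\ell\ge\ell_0$ the function $u_\ell^--u^R$ has maximum zero, which by (b) is attained at an interior point. Near this point, (a) gives
\[
\mathcal Au_\ell^--\mathcal Au^R\ge\varrho^{-3}+W'(u_\ell^-)-W'(u^R)>0.
\]
Since $A$ is bounded and uniformly positive definite, the difference is a strict weak subsolution of a linear, uniformly elliptic equation in divergence form. This contradicts the strong maximum principle.

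Letting $R\to\infty$ along a subsequence, we obtain an entire minimizer $u_q$ with $u_{\ell_0}^-\le u_q\le1$. By (d), $u_q\to1$ at infinity in $\{w\ge\epsilon|X|^{3/2}\}$. Since $F$ is even, the same argument applies to $-u^R$, $-w$ and $W(-\,\cdot)$, and gives $u_q\to-1$ at infinity in $\{w\le-\epsilon|X|^{3/2}\}$. The remaining region fills a fraction $O(\epsilon)$ of each ball centered at the origin. As $\epsilon$ is arbitrary, $u_q(e^s\,\cdot)-\chi_{e^{-s}E_q}\to0$ in $L^1_{loc}$, and \eqref{eq:conj} concludes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $Y$ generate the geodesic flow on the unit tangent bundle $N$ of a closed hyperbolic $k$-manifold. By Anosov's structural stability theorem \cite{Anosov}, if $\VV$ is small, every field in $\VV$ generates an Anosov flow which is orbit equivalent to that of $Y$. So this flow has no equilibria, has positive entropy and dense periodic orbits, and admits a point $q$ whose $\alpha$- and $\omega$-limit sets both equal $N$.

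Take $E:=E_q$, $u:=u_q$ and $\mathcal B:=\{E_{q'}:q'\in N\}$. A cone in $\mathcal B$ would have its vertex at the only singular point, the origin, and by \eqref{eq:conj} it would correspond to an equilibrium. Thus (i)--(iii) follow from Theorems \ref{thm:main} and \ref{thm:AC}. Finally, a continuous function which is monotone under dilations has a limit along $e^sE$ as $s\to\infty$, so it takes the same value at all blow-ups of $E$. This is (iv).
\end{proof}

\end{document}
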